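\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\title{Thick subcategories beyond finitely generated modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{thm}{Theorem}
\newtheorem*{Thm1}{Theorem~1}
\newtheorem*{Thm2}{Theorem~2}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\uMod}{\operatorname{\underline{Mod}}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Thick}{\operatorname{Thick}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
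\newcommand{\lto}{\longrightarrow}
\def\La{\Lambda}\def\Ga{\Gamma}\def\p{\phi}\def\e{\varepsilon}
\def\B{{\mathcal B}}\def\C{{\mathcal C}}\def\D{{\mathcal D}}
\def\E{{\mathcal E}}\def\cS{{\mathcal S}}\def\T{{\mathcal T}}
\def\U{{\mathcal U}}\def\V{{\mathcal V}}\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\bbN{\mathbb N}\def\bbQ{\mathbb Q}\def\bbZ{\mathbb Z}
\def\bbP{\mathbb P}
\def\bfD{\mathbf D}\def\bfK{\mathbf K}\def\bfL{\mathbf L}

\begin{document}

\begin{abstract}
We show that a non-zero smashing subcategory of the derived or the stable
category of a finite dimensional algebra need not contain any non-zero
compact object. This happens for all large tensor powers of every algebra
which is not Morita equivalent to a product of local algebras. For the
powers of a finite group it happens precisely when the group is not
$p$-nilpotent. In addition, membership in a thick subcategory is
undecidable over a fixed group algebra, and no algorithm recognizes the
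virtually Gorenstein algebras.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and $\La$ a finite dimensional
$k$-algebra. We write $\Mod\La$ for the category of right $\La$-modules,
$\mod\La$ for the finitely generated ones, and $\proj\La$ and $\inj\La$ for
the projectives and injectives in $\mod\La$. As in \cite{BK}, the two halves
of a {\em cotorsion pair} are each other's orthogonal with respect to
$\Ext^{>0}$, and special approximations are required to exist.

The Gorenstein projective modules form the left half of a cotorsion pair.
Beligiannis and Krause \cite{BK} proved that they are all filtered colimits
of finitely generated Gorenstein projectives if and only if $\La$ is
virtually Gorenstein, and that this holds if and only if
$\Thick(\proj\La\cup\inj\La)$ is contravariantly finite in $\mod\La$. Two
general questions lie behind these results. How much of a cotorsion pair is
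visible in $\mod\La$? And how well can one control a thick subcategory which
is given by generators?

For the first question, Krause and Solberg \cite[Conjecture~7.9]{KS}
proposed the following answer.
\medskip

{\em If both halves of a cotorsion pair $(\X,\Y)$ are closed under filtered
colimits, then every module in $\X$ is a filtered colimit of modules in
$\X\cap\mod\La$.}
\medskip

When $\La$ is self-injective and $\X$ is thick, this is the telescope
conjecture for the stable category $\uMod\La$, which asserts that every
smashing subcategory is generated by compact objects. There are positive
results under bounds on homological dimensions \cite{AST} and when the
transfinite radical vanishes \cite{S}, and the version with countably
generated modules always holds \cite{SS}. The telescope conjecture is true
for derived categories of hereditary rings \cite{KSt} and for tensor ideals
in the stable category of a finite group \cite{BIK}. It fails for derived
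categories of some non-noetherian rings \cite{Ke}, and Frolov has recently
shown that it fails for a smooth and proper category \cite[Theorem~1.3]{F}.

One could still hope that a non-zero smashing subcategory contains at least
one non-zero compact object, provided that the morphism spaces between
compact objects are finite dimensional. We show that even this is false, for
very familiar algebras. Let us call a finite dimensional algebra $A$ {\em
linked} if $\Ext^1_A(S,S')\neq 0$ for some non-isomorphic simple modules
$S,S'$. This just means that $A$ is not Morita equivalent to a product of
local algebras.

\begin{Thm1}
There is an integer $d$ such that the following holds for every linked
algebra $A$ and $\La=A^{\otimes n}$ with $n\geq d$.
\begin{enumerate}
\item The category $\bfD(\Mod\La)$ has continuum many smashing subcategories
which contain no non-zero compact object.
\item If $A$ is self-injective, then the same is true for $\uMod\La$. These
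subcategories give cotorsion pairs $(\X,\Y)$ for $\Mod\La$ with both halves
closed under filtered colimits and $\X\cap\mod\La=\proj\La$.
\end{enumerate}
\end{Thm1}

For the powers of a finite group $G$ this leads to a dichotomy. If $G$ is
$p$-nilpotent, then the telescope conjecture holds for all of them.
Otherwise all large powers have non-zero smashing subcategories without
non-zero compact objects; see (\ref{se:groups}).

The proof has two ingredients. We construct a semi-orthogonal chain of
modules indexed by $\bbQ$ over one particular algebra, and we show that the
derived category of any finite direct category is a retract of the
categories in Theorem~1. The second ingredient also bears on the second
question.

\begin{Thm2}
Let $k$ be the algebraic closure of a prime field.
\begin{enumerate}
\item No algorithm decides whether a finite dimensional $k$-algebra is
virtually Gorenstein.
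\item Fix a linked self-injective algebra $A$, and let $\La=A^{\otimes n}$
with $n$ sufficiently large. No algorithm decides for $X,Y\in\mod\La$
whether $Y$ belongs to $\Thick(\La\oplus X)$.
\end{enumerate}
\end{Thm2}

Part (2) applies to group algebras. In contrast, membership in a thick
tensor ideal is decided by support varieties \cite{BCR}.

Several of the ideas have precedents. Systems of maps indexed by $\bbQ$, and
examples made from string modules, are due to Prest \cite{P}.
\v{S}\v{t}ov\'{\i}\v{c}ek \cite{S} related them to the telescope conjecture,
following Krause's description of smashing subcategories through ideals
\cite{K1}. Separating modules along an infinite orbit of parameters goes
back to Schulz \cite{Sc}, and a twist by an automorphism also occurs in
\cite{F}. What excludes all compact objects here is the semi-orthogonality
of the chain. Our value of $d$ is large and certainly not optimal, and we do
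not treat local algebras.

\section{Retracts of triangulated categories}

\subsection{Localizing subcategories}\label{se:loc}

Let $\T$ be a compactly generated triangulated category and $\T^c$ its
subcategory of compact objects. For a class $\cS$ of objects, $\Loc(\cS)$ is
the smallest thick subcategory which contains $\cS$ and is closed under
coproducts. We write $\cS^\perp$ for the objects $Y$ with $\Hom(X,Y[n])=0$
for all $X\in\cS$ and $n\in\bbZ$. A {\em torsion pair} $(\U,\V)$ consists of
thick subcategories, each the orthogonal of the other, such that every
object fits into a triangle $U\to X\to V\to$ with $U\in\U$ and $V\in\V$. One
calls $\U$ {\em smashing} if $\V$ is closed under coproducts. We use two
standard facts.
\begin{enumerate}
\item[(L1)] For any set $\cS$ of objects, $(\Loc(\cS),\cS^\perp)$ is a
torsion pair \cite[\S7.2]{K2}.
\item[(L2)] Let $\cS\subseteq\T^c$. Then the localization functor
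$\T\to\cS^\perp\subseteq\T$ preserves coproducts, and every map from a
compact object to an object of $\Loc(\cS)$ factors through an object of
$\Thick(\cS)$. In particular, $\Loc(\cS)\cap\T^c=\Thick(\cS)$
\cite[\S2]{N}.
\end{enumerate}

\subsection{Retracts}\label{se:retract}

A finite category $\C$ is {\em direct} if its objects can be ordered so that
every non-identity morphism strictly increases the order. We identify
functors $\C\to\Mod k$ with right modules over the category algebra $k\C$,
which has finite global dimension. Finite posets are examples.

\begin{defn}
An algebra $R$ of finite global dimension is a {\em retract} of $\T$ if
there are exact functors
$$F\colon\bfD^b(\mod R)\lto\T^c\quad\text{and}\quad
H\colon\T^c\lto\bfD(\Mod R)$$
with the following properties.
\begin{enumerate}
\item[(R1)] $HF\cong-\otimes_kW$ for some graded vector space $W\neq 0$.
\item[(R2)] If $C\in\Thick(FR)$ and $HC=0$, then $C=0$.
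\end{enumerate}
\end{defn}

Note that (R1) implies $H(\Thick(F\cS))\subseteq\Loc(\cS)$ for every
$\cS\subseteq\bfD^b(\mod R)$.

\subsection{Tensor powers}\label{se:power}

\begin{thm}
For each finite direct category $\C$ there is an integer $d(\C)$ with the
following property. If $A$ is linked and $n\geq d(\C)$, then $k\C$ is a
retract of $\bfD(\Mod A^{\otimes n})$, and also of $\uMod A^{\otimes n}$
when $A$ is self-injective.
\end{thm}
\begin{proof}
We may assume that $A$ is given by a quiver with admissible relations. There
is an arrow $\alpha$ joining two distinct vertices. Let $e$ be the sum of
the two corresponding idempotents. Together with $\alpha$ they span a
subalgebra $A_2\subseteq eAe$, the algebra of the poset $\{0<1\}$. Sending
all other vertices and arrows to zero gives a retraction $eAe\to A_2$ with
nilpotent kernel.

Suppose first that $\C=P$ is a poset, and let $\Ga=A^{\otimes m}$ with
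$m\geq|P|$. By means of its principal ideals, $P$ embeds as a full subposet
into $\{0<1\}^m$. Thus $kP=fA_2^{\otimes m}f$ for an idempotent $f$. Putting
$T=f\Ga f$, we obtain algebra maps $kP\to T\to kP$ whose composite is the
identity, and the second map has nilpotent kernel. Define
$$F_0X=X\otimes^\bfL_{kP}f\Ga\quad\text{and}\quad
H_0Y=Yf\otimes^\bfL_TkP\quad(Y\in\bfD(\Mod\Ga)).$$
Then $H_0F_0\cong\operatorname{id}$. The left $T$-module $T$ has a finite
filtration whose factors are $kP$-modules, so $H_0Y=0$ implies $Yf=0$. This
means $Y\in(f\Ga)^\perp$, and (R2) follows. Hence $kP$ is a retract of
$\bfD(\Mod\Ga)$.

Now let $A$ be self-injective and $\La=\Ga\otimes A$. We identify $\uMod\La$
with the homotopy category of acyclic complexes of projective
$\La$-modules. Complexes with finitely generated terms are compact. Choose a
complete resolution $E$ of a non-projective simple $A$-module, with finitely
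generated terms. Viewing $F_0$ as a functor
$\bfK^b(\proj kP)\to\bfK^b(\proj\Ga)$, we put
$$FX=F_0X\otimes_kE\quad\text{and}\quad HY=H_0\Hom_A(E,Y).$$
Since $F_0X$ is finite dimensional, we have
$\Hom_A(E,FX)=F_0X\otimes_k\Hom_A(E,E)$. So (R1) holds with
$W=H^*\Hom_A(E,E)\neq0$. If $HY=0$, then the complex
$\Hom_A(E,Y)f=\Hom_\La(F(kP),Y)$ is acyclic. This gives (R2).

Finally let $\C$ be arbitrary. The appendix provides a finite poset $P$ and
a functor $\pi\colon P\to\C$ such that
$\bfL\pi_!\,\pi^*\cong\operatorname{id}$ on $\bfD(\Mod k\C)$. Let $(F,H)$ be
one of the pairs constructed for $P$. Then $(F\pi^*,\bfL\pi_!H)$ satisfies
(R1). If $C\in\Thick(F\pi^*k\C)$, then $HC$ lies in $\Loc(\pi^*k\C)$, which
is the essential image of the fully faithful functor $\pi^*$. So
$\bfL\pi_!HC=0$ implies $HC=0$, and then $C=0$. We may take $d(\C)=|P|+1$.
\end{proof}

\section{Semi-orthogonal chains}

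\subsection{Chains and smashing subcategories}\label{se:chain}

\begin{defn}
A {\em chain} in a triangulated category consists of objects $X_q$
($q\in\bbQ$) and non-zero maps $\p_{q'q}\colon X_q\to X_{q'}$ ($q<q'$) such
that
$$\p_{q''q'}\p_{q'q}=\p_{q''q}\quad\text{and}\quad
\Hom(X_{q'},X_q[n])=0\quad\text{for all $q<q'<q''$ and $n\in\bbZ$}.$$
\end{defn}

For $I\subseteq\bbQ$ we write $X_I=\{X_q\mid q\in I\}$.

\begin{lem}
Let $(X_q,\p_{q'q})$ be a chain in $\bfD^b(\mod R)$, where $R$ has finite
global dimension, and let $I,I'\subseteq\bbQ$ be finite.
\begin{enumerate}
\item If $I\cap I'=\varnothing$, then $\Loc(X_I)\cap\Loc(X_{I'})=0$ in
$\bfD(\Mod R)$.
\item If $I\cap[q,q']=\varnothing$ and $W\neq0$, then $\p_{q'q}\otimes_kW$
does not factor through an object of $\Loc(X_I)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $s\in\bbQ$ let $L_s$ be the localization functor with kernel
$\Loc(X_{>s})$. By (L2) it preserves coproducts. It annihilates $X_r$ for
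$r>s$ and fixes the objects of $\Loc(X_{\leq s})$.

(1) Use induction on $|I\cup I'|$. Let $q$ be the largest element, say
$q\in I$, and choose $s<q$ above all the other elements. An object $Z$ in
the intersection is fixed by $L_s$, since $Z\in\Loc(X_{I'})$. Hence
$Z\cong L_sZ$ lies in $\Loc(X_{I\setminus\{q\}})$.

(2) Applying $L_{q'}$ to a factorization, we obtain one through an object of
$\Loc(X_{<q})\subseteq X_q^\perp$. This forces $\p_{q'q}=0$.
\end{proof}

\begin{prop}
Suppose that $R$ is a retract of $\T$ and that $\bfD^b(\mod R)$ contains a
chain. Then there are pairwise distinct smashing subcategories
$\U_J\subseteq\T$, indexed by the subsets $J\subseteq\bbZ$, with
$\U_J\cap\T^c=0$. Moreover, $\U_J^\perp$ consists of the objects $Y$ with
$\Hom(\psi,Y)=0$ for all $\psi$ in a certain set of maps in $\T^c$.
\end{prop}
\begin{proof}
Let $\V_J$ be the class of objects $Y$ such that
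$$\Hom(F\p_{q'q},Y[n])=0\quad\text{whenever $n\in\bbZ$, $j\in J$, and
$j<q<q'<j+1$}.$$
It is closed under coproducts, because each $FX_q$ is compact.

Fix a dense subset $Q\subseteq\bbQ$. For each $j\in J$ and each sequence
$r_1<r_2<\cdots$ in $Q\cap(j,j+1)$, form the homotopy colimit of
$FX_{r_1}\to FX_{r_2}\to\cdots$. Let $\cS$ be the set of these objects. We
claim that $\cS^\perp=\V_J$. For $Y\in\V_J$ the towers
$\Hom(FX_{r_i},Y[n])$ have zero transition maps, so Milnor's sequence gives
$Y\in\cS^\perp$. Conversely, given $j<q<q'<j+1$, choose the sequence inside
$(q,q')$. Then $F\p_{q'q}$ factors through its homotopy colimit. This proves
the claim. By (L1), the subcategory $\U_J=\Loc(\cS)$ is smashing and is the
left orthogonal of $\V_J$. In particular, it does not depend on $Q$.

Let $C\in\U_J$ be compact, and choose two disjoint dense subsets $Q$ and
$Q'$. By (L2) there are finite sets $I\subseteq Q$ and $I'\subseteq Q'$ such
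that $C$ lies in both $\Thick(FX_I)$ and $\Thick(FX_{I'})$. Hence $HC$ lies
in $\Loc(X_I)\cap\Loc(X_{I'})$, which is zero by the lemma. Now (R2) gives
$C=0$.

It remains to recover $J$ from $\U_J$. Let $j<q<q'<j+1$. If $j\in J$, then
we have seen that $F\p_{q'q}$ factors through $\U_J$. Suppose that it does
so for some $j\notin J$. By (L2) it factors through $\Thick(FX_I)$ for a
finite set $I$ disjoint from $(j,j+1)$. Applying $H$ contradicts part (2) of
the lemma.
\end{proof}

\subsection{A chain of strings}\label{se:strings}

We first construct a chain over an infinite category. Let $\B$ be the direct
category with objects $a,b,o,y,z,a',b'$ which is generated by the arrows
\begin{align*}
&a\to o,\quad a\to y,\quad b\to b' &&\text{of degree $1$},\\
&a\to a',\quad b\to o,\quad b\to z,\quad o\to a',\quad o\to b',\quad
y\to b',\quad z\to a' &&\text{of degree $0$},
\end{align*}
subject to the two relations
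$$(a\to o\to b')=(a\to y\to b')\quad\text{and}\quad
(b\to o\to a')=(b\to z\to a').$$
The degree extends additively to all morphisms. It is at most $1$, and every
morphism of degree $1$ starts at one of the sources $a,b$. Let $\tilde\B$ be
the category with objects $\beta_n$ ($\beta\in\B$, $n\in\bbN$) and one
morphism $\beta_n\to\beta'_{n+\deg f}$ for each $f\colon\beta\to\beta'$.

There are two {\em routes} from $o_n$ to $o_{n+1}$:
$$(-)\quad o_n\to a'_n\leftarrow a_n\to o_{n+1}\qquad\qquad
(+)\quad o_n\leftarrow b_n\to b'_{n+1}\leftarrow o_{n+1}.$$
A word $w=w_0\cdots w_{m-1}$ in the letters $-,+$ determines a path from
$o_0$ to $o_m$, which takes the route $w_n$ at step $n$. Let $M_w$ be the
representation which is $k$ at the vertices of this path and zero elsewhere,
the arrows of the path acting as identities. The relations hold, because the
support never contains both $a_n$ and $b'_{n+1}$, nor both $b_n$ and $a'_n$.

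Choose an enumeration $q_0,q_1,\ldots$ of $\bbQ$. For $q=q_m$ put $M_q=M_w$,
where $w_n$ is the sign of $q-q_n$ for $0\leq n<m$.

\begin{prop}
The representations $M_q$ form a chain, with respect to suitable maps.
\end{prop}
\begin{proof}
Let $q<q'$ and let $j$ be the least index with $q\leq q_j\leq q'$. The two
words have the same first $j$ letters; denote this prefix by $v$. After $v$,
the word of $q$ ends or continues with the arrow $o_j\to a'_j$. Thus $M_v$
is a quotient of $M_q$. The word of $q'$ ends or continues with the arrow
$o_j\leftarrow b_j$. Thus $M_v$ is a subrepresentation of $M_{q'}$. Let
$\p_{q'q}$ be the composite $M_q\to M_v\to M_{q'}$. It is non-zero at $o_0$.
These maps compose as required, because the index $j$ for $[q,q'']$ is the
smaller of the indices for $[q,q']$ and $[q',q'']$.

Put $M=M_{q'}$ and $N=M_q$. The quiver of $\tilde\B$ has no paths of length
three. So $\Ext^*(M,N)$ is the cohomology of the standard complex
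$$\prod_{\text{vertices }s}\Hom(M(s),N(s))\lto
\prod_{\text{arrows }s\to t}\Hom(M(s),N(t))\lto
\prod_{\text{relations }s\leadsto t}\Hom(M(s),N(t)).$$
The first differential is
$(\delta h)_\alpha=N(\alpha)h_s-h_tM(\alpha)$. For the second, a path
$\beta\alpha$ in a relation contributes
$\pm(N(\beta)g_\alpha+g_\beta M(\alpha))$.

Assign to step $n$ the vertices $o_n,a_n,a'_n,b_n,b'_{n+1}$, the six arrows
of the two routes from $o_n$ to $o_{n+1}$, and the relations
$a_n\leadsto b'_{n+1}$ and $b_n\leadsto a'_n$. All other factors of the
complex vanish. The steps $\leq n$ form a subcomplex. We check that the
subquotient belonging to each step is acyclic.

Let $m$ be the length of the shorter word. For $n<m$ the letter of $M$ is
not smaller than the letter of $N$, which leaves the following cases.
\begin{itemize}
\item Both letters are $-$. The vertices $o_n,a'_n,a_n$ and the three arrows
of this route contribute. The differential
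$(h_o,h_{a'},h_a)\mapsto(h_o-h_{a'},h_a-h_{a'},h_a)$ is bijective.
\item Both letters are $+$. In the same way we get the bijection
$(h_o,h_b,h_{b'})\mapsto(h_b-h_o,h_b-h_{b'},-h_{b'})$.
\item The letter of $M$ is $+$ and that of $N$ is $-$. The vertex $o_n$, the
arrows $b_n\to o_n$ and $o_n\to a'_n$, and the relation $b_n\leadsto a'_n$
contribute. The complex $k\to k^2\to k$ has the maps $h\mapsto(-h,h)$ and
$(g,g')\mapsto g+g'$, so it is acyclic.
\end{itemize}
Now let $n=m$. If $q'=q_m$, then $M$ ends and the letter of $N$ is $-$. Only
$o_m$ and $o_m\to a'_m$ contribute. If $q=q_m$, then $N$ ends and the letter
of $M$ is $+$. Only $o_m$ and $b_m\to o_m$ contribute. In both cases the
differential $k\to k$ is bijective. The steps $n>m$ contribute nothing.
\end{proof}

\subsection{A chain over a finite category}\label{se:finite}

Next we record the level $n$ as the monodromy of a local system on a circle.
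Choose $\ell\in\{2,3\}$ invertible in $k$. Let $\lambda_0$ be a primitive
$\ell$th root of unity, and choose $\lambda_{n+1}$ with
$\lambda_{n+1}^\ell=\lambda_n$. These scalars are pairwise distinct and
different from $1$.

Let $K$ be the category with two objects and two arrows
$\xi,\eta\colon0\to1$. Let $K'$ have the objects $0_i,1_i$ and the arrows
$\xi_i\colon0_i\to1_i$ and $\eta_i\colon0_i\to1_{i+1}$, for
$i\in\bbZ/\ell$. We consider two functors $u,v\colon K'\to K$. The functor
$v$ forgets the indices, while $u$ sends $\eta_0$ to $\eta$ and all other
arrows to $\xi$.

Call a representation of $K$ or $K'$ a {\em line} if all its spaces are
one-dimensional and all arrows act invertibly. A line is determined up to
isomorphism by its {\em monodromy} $\mu\in k^\times$, the product of the
scalars on the $\eta$-arrows divided by the product on the $\xi$-arrows.
Lines with different monodromy have no $\Ext^*$. For a line $L$ we have
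$\Ext^j(L,L)=k$ when $j=0,1$, and zero otherwise. Here we identify a
self-extension with the scalar $t$ if the corresponding deformation over
$k[\e]/(\e^2)$ has monodromy $\mu(1+t\e)$. The functor $u^*$ preserves the
monodromy and $v^*$ raises it to the $\ell$th power. So they act on $\Ext^1$
by $1$ and by $\ell$, respectively.

Put $K_\beta=K'$ for $\beta\in\{a,b\}$ and $K_\beta=K$ for the other objects
of $\B$. For a non-identity morphism $f$ starting at $a$ or $b$, put $K_f=u$
if $\deg f=0$ and $K_f=v$ if $\deg f=1$. For all other morphisms let $K_f$
be the identity. This is a functor from $\B$ to categories, and we denote by
$\C_\ell$ its Grothendieck construction. Thus the objects of $\C_\ell$ are
the pairs $(\beta,c)$ with $c\in K_\beta$, and a morphism
$(\beta,c)\to(\beta',c')$ consists of morphisms $f\colon\beta\to\beta'$ and
$K_fc\to c'$. This category is finite and direct. A representation $X$ of
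$\C_\ell$ is a family of representations $X_\beta$ of the $K_\beta$ with
compatible maps $X_\beta\to K_f^*X_{\beta'}$.

\begin{prop}
The category $\bfD^b(\mod k\C_\ell)$ contains a chain.
\end{prop}
\begin{proof}
Let $L_n$ be a line over $K$ with monodromy $\lambda_n$, and fix
isomorphisms $u^*L_n\cong v^*L_{n+1}$. Put $L_{\beta,n}=u^*L_n$ for
$\beta\in\{a,b\}$ and $L_{\beta,n}=L_n$ otherwise. We get isomorphisms
$L_{\beta,n}\cong K_f^*L_{\beta',n+\deg f}$ for all
$f\colon\beta\to\beta'$, and they are compatible with composition. Therefore
$$(\Phi M)_\beta=\bigoplus_{n}M(\beta_n)\otimes_kL_{\beta,n}$$
defines a faithful functor $\Phi$ from finite dimensional representations of
$\tilde\B$ to $\mod k\C_\ell$. By Proposition~\ref{se:strings}, it suffices
to show that $\Ext^*(M,N)=0$ implies $\Ext^*(\Phi M,\Phi N)=0$.

The functor $X\mapsto X_\beta$ has a right adjoint $J_\beta$, given by
$(J_\beta U)_{\beta'}=\prod_{f\colon\beta'\to\beta}K_f^*U$. Both functors
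are exact, so $\Ext^*(X,J_\beta U)\cong\Ext^*(X_\beta,U)$. Every
representation $Y$ has a finite coresolution with $i$th term
$$\prod_{\beta^0\to\cdots\to\beta^i}J_{\beta^0}(K_f^*Y_{\beta^i}),$$
where the product runs over the sequences of non-identity morphisms and $f$
denotes the composite. Indeed, the value of this complex at $(\beta,c)$ is
the normalized cochain complex of the category $\beta/\B$ with coefficients
in $(g\colon\beta\to\beta')\mapsto Y(\beta',K_gc)$, and $\beta/\B$ has an
initial object. We obtain a spectral sequence
$$E_1^{ij}=\prod_{\beta^0\to\cdots\to\beta^i}
\Ext^j(X_{\beta^0},K_f^*Y_{\beta^i})\;\Longrightarrow\;\Ext^{i+j}(X,Y).$$

Take $X=\Phi M$ and $Y=\Phi N$. Only the rows $j=0,1$ are non-zero.
Comparing monodromies shows that both have the terms
$$\prod_{\beta^0\to\cdots\to\beta^i}\prod_n
\Hom_k\big(M(\beta^0_n),N(\beta^i_{n+\deg f})\big).$$
The row $j=0$ is the normalized bar complex which computes $\Ext^*(M,N)$
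over $\tilde\B$. In the row $j=1$, the face which omits $\beta^0$ is
multiplied by $\ell^{\deg(\beta^0\to\beta^1)}$, and the other faces are
unchanged. Rescaling the factors with index $n$ by $\ell^n$ identifies the
two rows. Hence both are acyclic when $\Ext^*(M,N)=0$.
\end{proof}

\section{Cotorsion pairs without finitely generated modules}

\subsection{The proof of Theorem 1}\label{se:proof1}

Put $d=\max\{d(\C_2),d(\C_3)\}$. The statements about smashing subcategories
follow by combining Theorem~\ref{se:power} with
Propositions~\ref{se:chain} and~\ref{se:finite}. The next lemma supplies the
cotorsion pairs.

\begin{lem}
Let $\La$ be self-injective and $(\U,\V)$ a torsion pair for $\uMod\La$.
Suppose that $\V$ is defined by the vanishing of $\Hom(\psi,-)$ for a set of
maps $\psi$ between compact objects. Then the preimages of $\U$ and $\V$ in
$\Mod\La$ form a cotorsion pair $(\X,\Y)$, and both are closed under
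filtered colimits.
\end{lem}
\begin{proof}
The group $\Ext^i_\La(X,Y)$ is the group of stable maps $X\to Y[i]$, and
triangles are induced by short exact sequences. So $(\X,\Y)$ is a cotorsion
pair; see also \cite[\S7]{KS}. The class $\Y$ is defined by the vanishing of
$\Ext^1_\La(\psi',-)$ for certain maps $\psi'$ in $\mod\La$. Hence it is
closed under filtered colimits and under the double dual $D^2$, where
$D=\Hom_k(-,k)$.

Let $X$ be a filtered colimit of modules $X_j\in\X$. Choose an exact
sequence $0\to X\to Y\to X'\to0$ with $Y\in\Y$ and $X'\in\X$. For each
$Z\in\Y$ we have
$$\Ext^1_\La(X,D^2Z)\cong D\Tor_1^\La(X,DZ)\cong
\varprojlim\Ext^1_\La(X_j,D^2Z)=0,$$
and therefore $\Ext^1_\La(Y,D^2Z)=0$. Taking for $Z$ a syzygy of $Y$, we see
that every map $Y\to D^2Y$ factors through a projective module. The
canonical map $Y\to D^2Y$ is a pure monomorphism, so $Y$ is a pure submodule
of a projective module. Thus $Y$ is flat, hence projective, and $X$ belongs
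to $\X$.
\end{proof}

\subsection{Finite groups}\label{se:groups}

\begin{cor}
Let $k$ have characteristic $p>0$. For a finite group $G$ the following are
equivalent.
\begin{enumerate}
\item The group $G$ is $p$-nilpotent.
\item For all $n$, each smashing subcategory of $\uMod k[G^n]$ is generated
by compact objects.
\item For some $n\geq d$, each non-zero smashing subcategory of
$\uMod k[G^n]$ contains a non-zero compact object.
\end{enumerate}
\end{cor}
\begin{proof}
(1) $\Rightarrow$ (2): The group $G^n$ is $p$-nilpotent. So its blocks are
nilpotent, and each is Morita equivalent to the group algebra of a $p$-group
\cite{Pu}. For a $p$-group every localizing subcategory of the stable
category is a tensor ideal, and smashing tensor ideals are generated by
compact objects \cite[Theorem~11.12]{BIK}.

(2) $\Rightarrow$ (3) is clear.

(3) $\Rightarrow$ (1): If $G$ is not $p$-nilpotent, then its principal block
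has at least two simple modules \cite[Corollary~6.13]{Na}. Thus $kG$ is
linked, and Theorem~1 applies to $k[G^n]=(kG)^{\otimes n}$.
\end{proof}

\subsection{Examples}\label{se:exm}

The corollary applies to the symmetric group $S_3$ in characteristic $3$ and
to the alternating group $A_4$ in characteristic $2$. For a geometric
example, take the Kronecker algebra $A=kK$. Its $n$th tensor power is
derived equivalent to $(\bbP^1)^n$. So for $n\geq d$ the derived category of
quasi-coherent sheaves on $(\bbP^1)^n$ has non-zero smashing subcategories
which contain no non-zero perfect complex.

\section{Virtually Gorenstein algebras}

In this section $k$ is the algebraic closure of a prime field. Algebras and
modules are given by structure constants.

\subsection{A family of complexes}\label{se:word}

Fix a finitely presented group $G_0$ with unsolvable word problem, as
provided by the theorem of Novikov and Boone \cite{Bo}.

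\begin{prop}
There is a finite direct category $\C$ with the following property, where
$R=k\C$. From a word $w$ in the generators of $G_0$ and their inverses one
can compute a two-term complex $X_w$ of finitely generated projective
$R$-modules such that
\begin{enumerate}
\item $R\in\Thick(X_w)$ if and only if $w=1$ in $G_0$, and
\item $X_w^\perp$ contains no non-zero finite dimensional module.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Pi$ be the free product of $G_0$ with the free monoid on $x,y,z$.
Choose a finite subset $\Sigma\subseteq\Pi$ which contains $1,x,y,z$, the
generators of $G_0$ and their inverses, and which is large enough that $\Pi$
is defined by the valid relations $gh=g'h'$ with $g,h,g',h'\in\Sigma$. Let
$\C$ have the objects $0,1,2$ and the morphisms
$$\C(0,1)=\C(1,2)=\Sigma,\qquad\C(0,2)=\Sigma\cdot\Sigma\subseteq\Pi,$$
composed by multiplication. The representations in which the two morphisms
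$0\to1\to2$ labelled $1$ act invertibly are the $k\Pi$-modules.

Consider the $1\times2$ matrix $\rho_w=x(w-1)(y,z)$. By Higman's
linearization \cite{H}, one can compute a matrix $\rho'_w$ with entries in
the span of $\Sigma$ which acts bijectively on a $k\Pi$-module if and only
if $\rho_w$ does. The matrix $\rho'_w$, read in $k\C(0,1)$, and the two
morphisms labelled $1$ define three maps between projective $R$-modules. Let
$X_w$ be the direct sum of their cones. Then a complex lies in $X_w^\perp$
if and only if each of its cohomology modules is a $k\Pi$-module $N$ for
which $\rho_w\colon N\to N^2$ is bijective. This gives (2).

If $w=1$, then $\rho_w=0$. So $X_w^\perp=0$, and $R\in\Thick(X_w)$ by (L1)
and (L2). If $w\neq1$, let $N$ be the free $kG_0$-module of countably
infinite rank. The image of $w-1$ on $N$ has countably infinite dimension.
Let $x$ map $N$ bijectively onto a complement of the kernel of $w-1$, and
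let $(y,z)$ map the image of $w-1$ bijectively onto $N^2$. Then $N$ is a
non-zero module in $X_w^\perp$.
\end{proof}

\subsection{The proof of Theorem 2}\label{se:proof2}

We begin with part (2). By Theorem~\ref{se:power}, the algebra $R$ is a
retract of $\uMod\La$ for large $n$, and a module representing $FX_w$ can be
computed from $w$. If $FR\in\Thick(FX_w)$, then (R1) gives $R\in\Loc(X_w)$,
and so $R\in\Thick(X_w)$. The converse is clear. Thus $FR\in\Thick(FX_w)$ if
and only if $w=1$. Since the thick subcategories of the stable category of
$\mod\La$ correspond to those of $\mod\La$ containing $\La$, part (2)
follows.

For part (1) put $B=R\otimes k[\e]/(\e^2)$, and view $R$-modules as
$B$-modules with $\e=0$. Write $X_w=(X^{-1}\xrightarrow{\sigma}X^0)$ and let
$M_w$ be the $B$-module $X^{-1}\oplus X^0$ on which $\e$ acts by $\sigma$.
The following result completes the proof.

\begin{prop}
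The algebra $\La_w=\left(\begin{smallmatrix}k&M_w\\0&B\end{smallmatrix}\right)$
is virtually Gorenstein if and only if $w=1$ in $G_0$.
\end{prop}
\begin{proof}
Write $\La=\La_w$ and $M=M_w$, and let $e$ be the idempotent with $e\La=B$.
Each $Y\in\mod\La$ fits into an exact sequence $0\to Ye\to Y\to S^m\to0$,
where $S$ is the simple injective module $(1-e)\La/M$. As $R$ has finite
global dimension, a $B$-module which is free over $k[\e]/(\e^2)$ has finite
projective dimension. This applies to $Ie$ for every injective $\La$-module
$I$. It follows that
$$\D:=\Thick(\proj\La\cup\inj\La)=\{Y\in\mod\La\mid Ye\in\Thick(B\oplus M)\}.$$

The module $M$ is an extension of $X^{-1}$ by $X^0$ with class
$\pm\sigma\otimes\tau$, where $\tau$ generates $\Ext^1(k,k)$ over
$k[\e]/(\e^2)$. The cone of $1\otimes\tau$ is perfect over $B$. So in
$\bfD^b(\mod B)$ the objects $B\oplus M$ and $B\oplus X_w$ generate the same
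thick subcategory. If $w=1$, then this subcategory contains all simple
modules. Hence $\Thick(B\oplus M)=\mod B$ by \cite[Appendix]{BK}. Thus
$\D=\mod\La$, and $\La$ is virtually Gorenstein by \cite[Theorem~1]{BK}.

Now let $w\neq1$. For a $B$-module $N$ put $hN=\Ker\e/\Img\e$. For a
projective $R$-module $Q$ and $i>0$ we have
$\Ext^i_B(Q,N)\cong\Hom_R(Q,hN)$, and multiplication by $\tau$ is the
identity up to sign. The long exact sequence for $M$ now shows that
\begin{equation}\tag{$*$}
\Ext^i_B(M,N)=0\text{ for all }i\gg0\quad\Longleftrightarrow\quad
hN\in X_w^\perp.
\end{equation}
Choose a non-zero $R$-module $N\in X_w^\perp$. The modules $Z\in\mod B$ with
$\Ext^i_B(Z,N)=0$ for $i\gg0$ form a thick subcategory, which contains $B$
and $M$ but not $R$. Therefore $\D\neq\mod\La$.

Suppose that $\La$ is virtually Gorenstein. Then $\D$ is contravariantly
finite and there is a cotorsion pair $(\D,\E)$ for $\mod\La$
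\cite[\S4.1]{BK}. For $E\in\E$ and $i>0$ we have
$\Ext^i_B(M,Ee)\cong\Ext^i_\La(M,E)=0$. By $(*)$ and
Proposition~\ref{se:word}(2) we get $h(Ee)=0$. So $Ee$ has finite projective
dimension and $E\in\D$. Every $Y\in\mod\La$ fits into an exact sequence
$0\to Y\to E\to Z\to0$ with $E\in\E$ and $Z\in\D$. Hence $\D=\mod\La$, a
contradiction.
\end{proof}

\subsection{Generation time}\label{se:time}

Orlov \cite{O} asked whether the generation times of the generators of the
bounded derived category of a smooth variety are bounded. The complexes
$X_w$ show that they need not be.

\begin{cor}
For large $n$, the generators of $\bfD^b(\operatorname{coh}(\bbP^1)^n)$ have
unbounded generation time.
\end{cor}
\begin{proof}
We work in $\bfD^b(\mod\Ga)$ with $\Ga=(kK)^{\otimes n}$, and we use the
notation from the proof of Theorem~\ref{se:power} for the category $\C$ of
(\ref{se:word}). Both $\Ga$ and $T$ have finite global dimension. Let $Z$ be
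the direct sum of the cones of
$$\Ga f\otimes^\bfL_Tf\Ga\lto\Ga\quad\text{and}\quad
F_0(kP)\lto F_0(\pi^*\bfL\pi_!\,kP).$$
Then $\bfL\pi_!H_0Z=0$ and $\Ga\in\Thick(F_0\pi^*R\oplus Z)$. Hence
$Y_w=F_0\pi^*X_w\oplus Z$ is a generator if and only if $R\in\Thick(X_w)$,
that is, if and only if $w=1$.

Starting from $\Ga_0=\Ga$, form triangles $U_i\to\Ga_i\to\Ga_{i+1}\to$ in
which the first map is a right approximation by finite sums of shifts of
$Y_w$. These can be computed. By the ghost lemma and its converse \cite{C},
$\Ga$ can be built from $Y_w$ in $N$ steps if and only if $\Ga_0\to\Ga_N$ is
zero. So a bound on the generation times would solve the word problem for
$G_0$.
\end{proof}

\begin{appendix}
\section{Subdivision}

Let $\C$ be a finite direct category. Denote by $P$ the set of sequences
$\sigma=(c_0\to\cdots\to c_n)$ of non-identity morphisms, with $n\geq0$.
Write $\tau\leq\sigma$ if $\tau$ arises from $\sigma$ by omitting objects
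and composing morphisms. The objects in a sequence are distinct, so this can
be done in at most one way, and $\pi(\sigma)=c_n$ defines a functor
$\pi\colon P\to\C$. Let $\pi_!$ be the left adjoint of
$\pi^*\colon\Mod k\C\to\Mod kP$. The following fact is classical; compare
\cite[\S7.3]{Ci}.

\begin{prop}
The counit $\bfL\pi_!\,\pi^*\to\operatorname{id}$ is invertible on
$\bfD(\Mod k\C)$.
\end{prop}
\begin{proof}
Both functors preserve coproducts, so it suffices to consider a module $X$.
The value of $\bfL\pi_!\,\pi^*X$ at $c$ is the derived colimit of
$(\sigma,g)\mapsto X(\pi\sigma)$ over the category $\pi/c$ of pairs
$(\sigma,g\colon\pi\sigma\to c)$. Let $P_c\subseteq\pi/c$ be the poset of
sequences ending at $c$. Its inclusion has a left adjoint, which prolongs
$\sigma$ by $g$ when $g$ is not an identity. So the derived colimit can be
computed over $P_c$. There the functor is constant with value $X(c)$, and
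$P_c$ is contractible because it has the least element $(c)$.
\end{proof}
\end{appendix}

\end{document}
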